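\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate,mathtools,hyperref}

\def\R{\mathbb R}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\avg}[1]{\langle#1\rangle}
\newcommand{\defeq}{\coloneqq}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Integrability and regularity of weak Euler solutions]{On the integrability and regularity of weak solutions of the Euler equations on $\R^d$}
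\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d \geq 2$ and $p \in [2,\infty)$. We show that every datum $\uu_0 \in L^p_\sigma(\R^d)$ has a global weak solution of the Euler equations which gains integrability and fractional differentiability, with scale-invariant bounds. For finite energy data on $\R^3$ the solution lies in $L^\infty(0,\infty;L^2)$ and satisfies
\[\norm{\uu}_{L^3(0,\infty;\dot{W}^{3/q-2/3,q})}^3 \leq C_q \norm{\uu_0}_{L^2}^2 \qquad \text{for all } q \in (3,9/2].\]
At Onsager's exponent $q = 3$ the corresponding statement fails for a Baire generic datum. For $r,s \in (2,\infty]$ we prove that all $L^p_\sigma$ data have a weak solution in $L^r(0,\infty;L^s)$ if and only if $\frac{1+d/p}{r} + \frac{d}{s} = \frac{d}{p}$ and $r \geq p+1$. This solves the Lebesgue space version of a problem of Lindberg. The solutions are not required to obey an energy inequality, and we show that on $\R^3$, for a Baire generic $L^2_\sigma$ datum, the gain of integrability is incompatible with the local energy inequality.
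\end{abstract}

\maketitle

\section{Introduction}
This paper is concerned with the amount of integrability and regularity that weak solutions of the incompressible Euler equations can have when the initial datum is an arbitrary element of $L^2_\sigma$ or $L^p_\sigma$. Although the equations contain no smoothing term, a whole family of scale-invariant space-time estimates turns out to be attainable for every datum. In the finite energy case the family ends at the Onsager exponent.

\subsection{Background}
Let $d \geq 2$, and denote by $L^p_\sigma$ the solenoidal vector fields in $L^p(\R^d)$. Consider the initial value problem
\begin{equation} \label{e:Euler}
\partial_t \uu + \Div (\uu \otimes \uu) + \nabla \pi = 0, \qquad \Div \uu = 0, \qquad \uu(\cdot,0) = \uu_0.
\end{equation}
By a \emph{weak solution} on $[0,T)$ we mean a solenoidal $\uu \in L^2_{\mathrm{loc}}(\R^d \times [0,T))$ such that
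\begin{equation} \label{e:Weak}
\int_0^T \int_{\R^d} (\uu \cdot \partial_t \varphi + \uu \otimes \uu : \nabla \varphi) \, dx \, dt + \int_{\R^d} \uu_0 \cdot \varphi(\cdot,0) \, dx = 0
\end{equation}
for every solenoidal $\varphi \in C_c^\infty(\R^d \times [0,T))$.

The flexibility of this notion was discovered by Scheffer~\cite{Sch93} and Shnirelman~\cite{Shn97} and explained by De Lellis and Sz\'ekelyhidi~\cite{DLS09,DLS10} through convex integration. On the torus, Wiedemann~\cite{Wie11} deduced that every $L^2_\sigma$ datum has a global weak solution of bounded energy. Very recently, Demmel and Wiedemann~\cite{DW26} obtained a solution whose energy never exceeds the initial one. These general existence theorems place the solution in $L^\infty_t L^2_x$, and Demmel and Wiedemann point out that even $L^3_{\mathrm{loc}}$ integrability, which is needed to formulate the local energy inequality, is unclear for their solutions.

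Much more regular solutions are known when the datum is not prescribed. Non-conservative solutions exist in $C^{1/3-}$~\cite{Ise18,BDSV19} and in $H^{1/2-} \cap L^{\infty-}$~\cite{NV23}, and admissible $C^{1/3-}$ solutions exist for a dense set of data~\cite{DRS21}. In the other direction, energy is conserved in $L^3_t B^{1/3}_{3,m}$ whenever $m < \infty$~\cite{CET94,CCFS08}.

For arbitrary data there is a scaling obstruction. Building on joint work with Guerra and Koch~\cite{GKL23}, Lindberg~\cite[\S 3]{Lin24} showed that if $r,s \in (2,\infty]$ and a non-meagre set of $L^p_\sigma$ data has weak solutions in $L^r(0,\infty;L^s)$, then
\begin{equation} \label{e:Scaling}
\frac{1+d/p}{r} + \frac{d}{s} = \frac{d}{p}.
\end{equation}
He also noted the absence of an existence theory for $p > 2$. When $d = 3$ and $p = 2$, the Besov classes with the same scaling include
\begin{equation} \label{e:Besov classes}
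L^r(0,\infty;\dot{B}^{\beta_r}_{r,m}), \qquad \beta_r \defeq \frac{11-3r}{2r},
\end{equation}
and $r = 3$ gives the Onsager exponent $\beta_3 = 1/3$. In~\cite[\S 1.3]{Lin24} Lindberg asked which $\uu_0 \in L^2_\sigma(\R^3)$ have a weak solution of bounded energy in $L^3(0,\infty;\dot{B}^{1/3}_{3,\infty})$ or, as a weaker requirement, in the spaces $L^r(0,\infty;L^s)$ with \eqref{e:Scaling} and $2 < s < 9/2$. His motivation was that a negative answer would rule out the corresponding uniform-in-viscosity bounds for Leray-Hopf solutions of the Navier-Stokes equations.

\subsection{The main result}
For $q \in [1,\infty)$ and $\sigma \in (0,1)$ we write
\[\norm{f}_{\dot{W}^{\sigma,q}}^q \defeq \int_{\R^d} \int_{\R^d} \frac{\abs{f(x+y)-f(x)}^q}{\abs{y}^{d+\sigma q}} \, dx \, dy,\]
so that $\dot{W}^{\sigma,q} = \dot{B}^\sigma_{q,q}$, and we set $\dot{W}^{0,q} \defeq L^q$.

\begin{theorem} \label{t:Main}
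Let $d \geq 2$, $p \in [2,\infty)$ and $\uu_0 \in L^p_\sigma(\R^d)$. There exists a weak solution $\uu$ of \eqref{e:Euler} on $[0,\infty)$ such that $\norm{\uu}_{L^\infty(0,\infty;L^p)} \leq C_{d,p} \norm{\uu_0}_{L^p}$ and
\begin{equation} \label{e:Main estimate}
\norm{\uu}_{L^r(0,\infty;\dot{W}^{\sigma,q})}^r \leq C_{d,p,q,r} \norm{\uu_0}_{L^p}^{r-1}
\end{equation}
for all exponents that satisfy
\begin{equation} \label{e:Exponents}
p+1 \leq r \leq q < \infty, \qquad q > p+1, \qquad \sigma = \frac{1+d/p}{r} + \frac{d}{q} - \frac{d}{p} \geq 0.
\end{equation}
\end{theorem}

One solution serves for all the exponents. For $d = 3$ and $p = 2$, the choice $r = 3$ gives a cubic bound of Kolmogorov type,
\begin{equation} \label{e:Cubic}
\int_0^\infty \norm{\uu(t)}_{\dot{W}^{3/q-2/3,q}}^3 \, dt \leq C_q \norm{\uu_0}_{L^2}^2, \qquad 3 < q \leq \frac{9}{2}.
\end{equation}
As $q \to 3$, the space in \eqref{e:Cubic} approaches $\dot{W}^{1/3,3}$. At the other end we get $\uu \in L^3(0,\infty;L^{9/2})$, and the choice $r = q = 11/3$ gives $\uu \in L^{11/3}(\R^3 \times (0,\infty))$. For comparison, the energy inequality of the Navier-Stokes equations yields the space-time exponent $10/3$. We know of no earlier estimate of the form \eqref{e:Main estimate} for arbitrary data.

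In the scale of Lebesgue spaces, Theorem \ref{t:Main} is optimal. Besides \eqref{e:Scaling} there is exactly one further obstruction.

\begin{theorem} \label{t:Lebesgue}
Let $d \geq 2$, $p \in [2,\infty)$ and $r,s \in (2,\infty]$. Then the three statements below are equivalent.
\begin{enumerate}[(i)]
\item The data $\uu_0 \in L^p_\sigma$ which have a weak solution in $L^r(0,\infty;L^s)$ form a non-meagre set. \label{i:Non-meagre}
\item Every $\uu_0 \in L^p_\sigma$ has a weak solution $\uu \in L^\infty(0,\infty;L^p)$ with $\norm{\uu}_{L^r(0,\infty;L^s)} \leq C \norm{\uu_0}_{L^p}^{1-1/r}$, where $C$ is independent of $\uu_0$. \label{i:All data}
\item Condition \eqref{e:Scaling} holds and $r \geq p+1$. \label{i:Exponents}
\end{enumerate}
If \eqref{e:Scaling} holds and $r < p+1$, then a Baire generic $\uu_0 \in L^p_\sigma$ has no weak solution in $L^r(0,T;L^s)$ for any $T > 0$.
\end{theorem}

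For $d = 3$ and $p = 2$, condition \eqref{i:Exponents} singles out the range $s \leq 9/2$. Thus, in the Lebesgue version of Lindberg's problem, the set of data in question is all of $L^2_\sigma$.

The proof of Theorem \ref{t:Main} has two parts. We first solve the linear relaxation of \eqref{e:Euler} from~\cite{DLS09} by a \emph{piecewise constant} field. In this field, the part of $\uu_0$ that lives on a dyadic cube is removed after one local turnover time, which we read off from a maximal function. This use of the maximal function and of a second order potential is close in spirit to solenoidal Lipschitz truncation~\cite{BDS13}.

We then turn each constant piece into an exact solution. Since we leave the pressure free, every constant state is the average of a \emph{single} shear flow. Inserting this shear flow at frequency $\lambda$ leaves an error only in a layer of thickness $O(1/\lambda)$, and cutting off with quadratic splines keeps the error piecewise constant, so that the step can be repeated. The scheme follows the tradition of piecewise affine convex integration~\cite{MS03}. The idea of extracting fractional regularity from such a scheme, by balancing the size of the interfaces against the volume still to be treated, is taken from R\"uland, Zillinger and Zwicknagl~\cite{RZZ18}. Because one lamination per step suffices here, we reach every exponent $\sigma < 1/q$.

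\subsection{Besov space regularity and the local energy inequality}
As in~\cite{Wie11}, the solutions of Theorem \ref{t:Main} attain their datum weakly, and their energy may exceed the initial energy by a bounded factor. Some violation of admissibility is unavoidable. We say that a weak solution $\uu \in L^\infty(0,T;L^2) \cap L^3(0,T;L^3)$, with pressure $\pi = (-\Delta)^{-1} \Div \Div (\uu \otimes \uu)$, satisfies the \emph{local energy inequality} if
\begin{equation} \label{e:LEI}
\int_{\R^3} \abs{\uu(t)}^2 \phi \, dx \leq \int_{\R^3} \abs{\uu_0}^2 \phi \, dx + \int_0^t \int_{\R^3} (\abs{\uu}^2 + 2\pi) \, \uu \cdot \nabla \phi \, dx \, d\tau
\end{equation}
for every non-negative $\phi \in C_c^\infty(\R^3)$ and a.e. $t \in (0,T)$.

\begin{theorem} \label{t:LEI}
For a Baire generic $\uu_0 \in L^2_\sigma(\R^3)$ and every $T > 0$, no weak solution $\uu \in L^\infty(0,T;L^2) \cap L^3(0,T;L^3)$ satisfies \eqref{e:LEI}.
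\end{theorem}

Together, the three theorems show that solvability in the classes \eqref{e:Besov classes} changes at the Onsager exponent.

\begin{corollary} \label{c:Besov}
Let $1 \leq r < 11/3$ and $r \leq m \leq \infty$, with $(r,m) \neq (3,\infty)$. The set of data $\uu_0 \in L^2_\sigma(\R^3)$ that have a weak solution in $L^\infty(0,\infty;L^2) \cap L^r(0,\infty;\dot{B}^{\beta_r}_{r,m})$ is all of $L^2_\sigma$ if $r > 3$, and it is meagre if $r \leq 3$.
\end{corollary}

In particular, \eqref{e:Cubic} is false for $q = 3$. The excluded pair $(r,m) = (3,\infty)$ is the Besov version of Lindberg's problem, and we do not settle it. Theorem \ref{t:Lebesgue} does show that it cannot be answered in the negative by passing to the spaces $L^r(0,\infty;L^s)$.

Section \ref{s:Preliminaries} collects facts on fractional Sobolev spaces and splines. The convex integration is carried out in \S \ref{s:Piecewise constant}, Theorem \ref{t:Main} is proved in \S \ref{s:Main}, and \S \ref{s:Necessity} contains the remaining proofs.

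\section{Preliminaries} \label{s:Preliminaries}
Constants $C$ may change from line to line. Unless stated otherwise, they depend only on the dimension and the exponents. We write $\avg{f}_A$ for the mean of $f$ over $A$, $\ell(Q)$ for the side length of a cube $Q$, and $\Omega_t \defeq \{x : (x,t) \in \Omega\}$ for $\Omega \subset \R^{d+1}$.

\subsection{Fractional Sobolev spaces and Whitney cells}

\begin{lemma} \label{l:Sobolev}
Let $q \in [1,\infty)$ and $\sigma \in [0,1/q)$.
\begin{enumerate}[(i)]
\item If the sets $\{f_i \neq 0\}$ are disjoint, then $\norm{\sum_i f_i}_{\dot{W}^{\sigma,q}}^q \leq 2^{q-1} \sum_i \norm{f_i}_{\dot{W}^{\sigma,q}}^q$.
\item Suppose $\abs{f} \leq A$, $f$ is supported in a ball of radius $h$, and the total variation of $f$ is at most $\lambda A h^{d-1}$, where $\lambda \geq 1$. Then $\norm{f}_{\dot{W}^{\sigma,q}}^q \leq C \lambda A^q h^{d-\sigma q}$.
\end{enumerate}
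\end{lemma}

\begin{proof}
Both claims are clear for $\sigma = 0$, so let $\sigma > 0$. In (i), at most two of the differences $f_i(x+y)-f_i(x)$ are non-zero. In (ii) we have
\[\norm{f(\cdot+y)-f}_{L^q}^q \leq (2A)^{q-1} \norm{f(\cdot+y)-f}_{L^1} \leq C \lambda A^q h^{d-1} \min\{\abs{y},h\},\]
and we integrate against $\abs{y}^{-d-\sigma q} dy$, using $0 < \sigma q < 1$.
\end{proof}

A hyperplane in $\R^{d+1}$ is \emph{horizontal} if $t$ is constant on it. Every other hyperplane has the form $\{\omega \cdot x = ct + c'\}$ with $\abs{\omega} = 1$, and we call $\abs{c}$ its \emph{speed}. We fix a rotated copy $E_0$ of $(0,1)^{d+1}$ with no horizontal face. A \emph{cell} of side $h(E) = h$ and speed $U > 0$ is a set
\[E = \{(x_0 + hx, \, t_0 + ht/U) : (x,t) \in E_0\}.\]
For a family $\mathcal{E}$ of cells, $t \in \R$ and $\alpha \in [0,1)$ we put
\[m_\alpha(\mathcal{E},t) \defeq \sum_{E \in \mathcal{E}, \, E_t \neq \emptyset} h(E)^{d-\alpha}.\]
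When $\Omega \subset \R^{d+1}$ is open and bounded, $\delta_{\Omega,U}$ denotes the distance to $\partial \Omega$ with respect to the norm $(\abs{x}^2+U^2t^2)^{1/2}$.

\begin{lemma} \label{l:Whitney}
Up to a null set, $\Omega$ is the union of a countable disjoint family $\mathcal{E}$ of cells $E \subset \Omega$ of speed $U$ such that
\[m_\alpha(\mathcal{E},t) \leq C \int_{\Omega_t} \delta_{\Omega,U}(x,t)^{-\alpha} \, dx \qquad \text{for all } t \in \R, \; \alpha \in [0,1).\]
\end{lemma}

\begin{proof}
By rescaling time we may take $U = 1$. Let $\mathcal{E}$ be a Whitney decomposition of $\Omega$ in the dyadic grid generated by $E_0$~\cite[Chapter VI]{Ste70}. The cubes $\frac{9}{8}E$ lie in $\Omega$ and have bounded overlap, and $\delta_{\Omega,1} \leq C h(E)$ on $\frac{9}{8}E$. If $E_t \neq \emptyset$, then $(\frac{9}{8}E)_t$ contains a ball of radius $h(E)/16$. Hence $h(E)^{d-\alpha} \leq C \int_{(\frac{9}{8}E)_t} \delta_{\Omega,1}^{-\alpha} \, dx$, and we sum over $E$.
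\end{proof}

\subsection{Quadratic splines}
For $n \in \N$ and $y \in \R^n$ let
\begin{equation} \label{e:Spline}
B_n(y) \defeq \abs{\{(a,b) \in [0,1]^2 : y_i - a - ib \in [0,1) \text{ for } i = 1,\dots,n\}}.
\end{equation}
This is the box spline whose list of directions $\Xi_n$ consists of $e_1,\dots,e_n$, $(1,\dots,1)$ and $(1,2,\dots,n)$. In other words, $B_n$ is the density of $\sum_{\xi \in \Xi_n} X_\xi \xi$, where the $X_\xi$ are independent and uniformly distributed in $[0,1]$.

Any $n$ of the $n+2$ directions are linearly independent. Therefore $B_n \in C^1_c(\R^n)$, and there are finitely many hyperplanes, the \emph{knot planes}, outside which $B_n$ is locally a polynomial of degree at most two~\cite[Chapter I]{BHR93}. Thus $\nabla^2 B_n$ is bounded and piecewise constant. It follows directly from \eqref{e:Spline} that
\begin{equation} \label{e:Spline sums}
\sum_{k \in \Z^n} B_n(y-k) = 1, \qquad \sum_{k \in \{0\} \times \Z^{n-1}} B_n(y-k) = B_1(y_1).
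\end{equation}
Moreover, $B_1''$ takes the values $1,-2,1$ on $(0,1),(1,2),(2,3)$ and vanishes outside $[0,3]$.

Given a dyadic cube $Q = 2^{-j}(k+[0,1)^d)$ we write $B_Q(x) \defeq B_d(2^j x - k)$. We need the following version of standard spline quasi-interpolation.

\begin{lemma} \label{l:Quasi-interpolation}
There exists $L = L(d) \geq 1$ with the following property. For every $\psi \in W^{2,1}_{\mathrm{loc}}(\R^d)$ there are coefficients $c_Q, \gamma_Q$ such that the functions $P_j \psi \defeq \sum_{\ell(Q) = 2^{-j}} c_Q B_Q$, $j \in \Z$, satisfy
\[P_j \psi - P_{j-1} \psi = \sum_{\ell(Q) = 2^{-j}} \gamma_Q B_Q\]
and, whenever $\ell(Q) = 2^{-j}$,
\begin{equation} \label{e:Quasi-interpolation}
\abs{\gamma_Q} + \ell(Q)^2 \norm{\nabla^2 P_j \psi}_{L^\infty(Q)} + \avg{\abs{P_j \psi - \psi}}_Q \leq C \ell(Q)^2 \avg{\abs{\nabla^2 \psi}}_{LQ}.
\end{equation}
\end{lemma}

\begin{proof}
Let $Y \defeq \sum_{\xi \in \Xi_d} \epsilon_\xi \xi$, where the $\epsilon_\xi$ are independent and uniformly distributed in $\{0,1\}$, and let $z \defeq \mathbb{E} Y$. Splitting off the first binary digit of each $X_\xi$ gives
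\[B_d(x) = \sum_{l \in \Z^d} a_l B_d(2x-l), \qquad a_l \defeq 2^d \, \mathbb{P}(Y = l).\]
If $0 \neq \eta \in \{0,1\}^d$, then $\xi \cdot \eta$ is odd for at least two of the directions $e_1,\dots,e_d$, $(1,\dots,1)$. The generating polynomial $\prod_\xi \frac{1}{2}(1+\zeta^\xi)$ of $Y$ therefore vanishes to second order at each $\zeta \in \{-1,1\}^d$ other than $(1,\dots,1)$. By summing over the characters of $\Z^d/2\Z^d$ we obtain
\begin{equation} \label{e:Sum rules}
\sum_{k \in \Z^d} a_{l-2k} = 1, \qquad \sum_{k \in \Z^d} (l-2k) a_{l-2k} = z \qquad \text{for all } l \in \Z^d.
\end{equation}

For $Q = 2^{-j}(l+[0,1)^d)$ let $c_Q = c_{j,l}$ be the mean of $\psi$ over the ball $B(2^{-j}(l+z),2^{-j})$, and let $\gamma_Q \defeq c_{j,l} - \sum_k a_{l-2k} c_{j-1,k}$. The formula for $P_j \psi - P_{j-1} \psi$ then holds.

If $\psi$ is affine, \eqref{e:Sum rules} gives $\gamma_Q = 0$. In this case $P_j \psi$ is independent of $j$ and tends to $\psi$ by \eqref{e:Spline sums}, so that $P_j \psi = \psi$. Thus, for a general $\psi$, the left-hand side of \eqref{e:Quasi-interpolation} does not change when we subtract an affine function from $\psi$. For $L$ large it is bounded by $C \avg{\abs{\psi}}_{LQ}$, and the Poincar\'e inequality yields \eqref{e:Quasi-interpolation}.
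\end{proof}

\section{The case of piecewise constant relaxed solutions} \label{s:Piecewise constant}

\begin{definition}
A \emph{state} is a pair $(\vv,S) \in \R^d \times \R^{d \times d}_{\mathrm{sym}}$. Its \emph{size} is $\max\{\abs{\vv},\abs{S}^{1/2}\}$, and it is \emph{exact} if $S - \vv \otimes \vv$ is a multiple of the identity matrix $I$. A locally integrable field of states is a \emph{relaxed solution} if, in the sense of distributions,
\[\partial_t \vv + \Div S = 0, \qquad \Div \vv = 0.\]
\end{definition}

A relaxed solution which is exact almost everywhere solves the Euler equations. In this section we prove the following quantitative convex integration result.

\begin{proposition} \label{p:Realisation}
Let $\Omega \subset \R^{d+1}$ be open and bounded, and suppose $(\vv,S)$ is locally constant in $\Omega$ and of size at most $U$. There exists a relaxed solution $(\w,W) \in L^1(\R^{d+1})$ on all of $\R^{d+1}$, vanishing outside $\Omega$, such that $(\vv+\w,S+W)$ is exact a.e. in $\Omega$. For all $q \in [1,\infty)$, $\sigma \in [0,1/q)$ and a.e. $t \in \R$ it satisfies
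\[\norm{\w(t)}_{\dot{W}^{\sigma,q}}^q \leq C U^q \int_{\Omega_t} \delta_{\Omega,U}(x,t)^{-\sigma q} \, dx, \qquad \norm{W(t)}_{L^1} \leq C U^2 \abs{\Omega_t}.\]
\end{proposition}

The proof consists of iterating the next lemma.

\begin{lemma} \label{l:Step}
There exists $K = K(d) \geq 1$ such that the following holds. Let $(\vv,S)$ be a constant state of size at most $1$ and let $\lambda \geq 1$. Then there are a relaxed solution $(\w,W)$ on $\R^{d+1}$, supported in $E_0$, and a countable disjoint family $\mathcal{E}$ of cells $E \subset E_0$ of speed $K$ such that
\begin{enumerate}[(i)]
\item $(\vv+\w,S+W)$ has size at most $K$, is constant on each $E \in \mathcal{E}$ and is exact a.e. in $E_0 \setminus \bigcup \mathcal{E}$;
\item the total variation of $\w(t)$ is at most $C\lambda$ for every $t$;
\item $m_\alpha(\mathcal{E},t) \leq C_\alpha \lambda^{\alpha-1}$ for every $t$ and every $\alpha \in [0,1)$.
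\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: the shear flow.} Let $\pi$ be the smallest eigenvalue of $S - \vv \otimes \vv$ and $e$ a corresponding unit eigenvector. Then
\[R \defeq S - \vv \otimes \vv - \pi I = \sum_{i=1}^{d-1} b_i \otimes b_i, \qquad b_i \cdot e = 0, \quad \abs{b_i} \leq C.\]
Let $(w_j)_{j \in \Z}$ be a sequence of period $2(d-1)$ that runs through the vectors $\pm \sqrt{d-1} \, b_i$, and set $G_j \defeq w_j \otimes w_j - R$. The periodic sequence $(w_j,G_j)$ has mean zero and takes values in the linear space
\[V \defeq \{(a,A) \in \R^d \times \R^{d \times d}_{\mathrm{sym}} : a \cdot e = 0, \; Ae = 0\}.\]
Hence there is a periodic sequence $(a_j,A_j)$ in $V$, bounded by $C$, with
\begin{equation} \label{e:Second differences}
(w_j,G_j) = (a_j,A_j) - 2(a_{j-1},A_{j-1}) + (a_{j-2},A_{j-2}).
\end{equation}

\emph{Step 2: a potential.} We use a second order potential of the kind introduced in~\cite{DLS09}. Write $\partial_e \defeq e \cdot \nabla$ and $D \defeq \partial_t + \vv \cdot \nabla$. For $(a,A) \in C^{1,1}(\R^{d+1};V)$ put $f \defeq Da + \Div A$ and
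\begin{align*}
\w &\defeq \partial_e^2 a - (\partial_e \Div a) \, e, \\
G &\defeq \partial_e^2 A - \partial_e f \otimes e - e \otimes \partial_e f + (\Div f + D \Div a) \, e \otimes e, \\
W &\defeq G + \vv \otimes \w + \w \otimes \vv.
\end{align*}
Then $\Div \w = 0$ and
\[\Div G = \partial_e^2 (\Div A - f) + (\partial_e D \Div a) \, e = -D\w,\]
so that $(\w,W)$ is a relaxed solution. Its entries are linear combinations of second derivatives of $(a,A)$, with bounded constant coefficients. If $(a,A)$ depends only on $e \cdot (x - t\vv)$ in some open set, then $Da$, $\Div a$ and $\Div A$ vanish in this set, and there $(\w,G) = \partial_e^2 (a,A)$.

\emph{Step 3: the cutoff.} Fix, once and for all, a linear isomorphism $T_0$ of $\R^{d+1}$ with first component $x_1$ such that the preimage of no knot plane of $B_{d+1}$ is horizontal. This is possible since there are only finitely many knot planes. Choose an orthogonal matrix $O$ with first row $e$ and set
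\[T(x,t) \defeq T_0(O(x-t\vv),t).\]
The first component of $T$ is $y_1 = e \cdot (x-t\vv)$. Since $\abs{\vv} \leq 1$, we have $\norm{T}, \norm{T^{-1}} \leq C$, and the preimages under $T$ of the knot planes have speed at most $C$. We define
\begin{equation} \label{e:Potential}
(a,A)(x,t) \defeq \lambda^{-2} \sum_k (a_{k_1},A_{k_1}) \, B_{d+1}(\lambda T(x,t) - k),
\end{equation}
where we sum over those $k \in \Z^{d+1}$ for which $B_{d+1}(\lambda T(\cdot) - k)$ is supported in $E_0$. Let $(\w,W)$ be given by Step 2. The supports in \eqref{e:Potential} have bounded overlap, and so $(\vv+\w,S+W)$ has size at most some $K = K(d) \geq 1$.

Let $E'$ be the (possibly empty) open cube of points of $E_0$ at distance greater than $C/\lambda$ from $\partial E_0$. For a suitable $C$, all terms omitted from \eqref{e:Potential} vanish in $E'$. By \eqref{e:Spline sums},
\[(a,A) = \lambda^{-2} \sum_{j \in \Z} (a_j,A_j) B_1(\lambda y_1 - j) \qquad \text{in } E'.\]
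Hence \eqref{e:Second differences} gives $(\w,G) = (w_j,G_j)$ at the points of $E'$ where $j < \lambda y_1 < j+1$. At these points
\[(\vv+\w,S+W) = \big(\vv + w_j, \, (\vv+w_j) \otimes (\vv+w_j) + \pi I\big),\]
which is an exact state.

\emph{Step 4: the interfaces.} Let $\Sigma$ be the union of $\partial E_0$, $\partial E'$ and, for each term of \eqref{e:Potential}, the part of its knot planes that lies in its support. Then $\Sigma$ is closed and $(\w,W)$ is locally constant outside $\Sigma$. Within any ball of radius $2/\lambda$, the set $\Sigma$ is covered by at most $C$ hyperplanes of speed at most $C$. In particular, the variation of $\w(t)$ in a ball of radius $1/\lambda$ is at most $C\lambda^{1-d}$. We cover $(E_0)_t$ by $C\lambda^d$ such balls and obtain (ii).

Let $\Omega \defeq E_0 \setminus (E' \cup \Sigma)$, and let $\mathcal{E}$ be the family of cells of speed $K$ given by Lemma \ref{l:Whitney}. Cells are connected, and so (i) holds. Since the faces of $E_0$ are not horizontal, $\Omega_t$ is covered by $C\lambda^{d-1}$ balls $B \subset \R^d$ of radius $1/\lambda$. The distance from $(x,t)$ to a hyperplane $H$ of bounded speed is comparable to $\operatorname{dist}(x,H_t)$. Using $\delta_{\Omega,K} \geq \operatorname{dist}(\cdot,\Sigma)$ we get, for each of these balls,
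\[\int_{B \cap \Omega_t} \delta_{\Omega,K}^{-\alpha} \, dx \leq C \int_B \Big( \lambda^\alpha + \sum_H \operatorname{dist}(x,H_t)^{-\alpha} \Big) dx \leq C_\alpha \lambda^{\alpha-d},\]
where the sum has at most $C$ terms. Now (iii) follows from Lemma \ref{l:Whitney}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:Realisation}]
Relaxed solutions and exact states are preserved by translations and by the scalings
\[(\vv,S) \mapsto \big(U' \vv(x/h,U't/h), \, (U')^2 S(x/h,U't/h)\big), \qquad h,U' > 0.\]
We may therefore apply Lemma \ref{l:Step} in any cell of speed $U'$ to a constant state of size at most $U'$. The resulting cells have speed $KU'$ and carry constant states of size at most $KU'$.

Let $\mathcal{E}_0$ be the family given by Lemma \ref{l:Whitney} for $\Omega$ and $U$. Suppose that $\mathcal{E}_i$ consists of disjoint cells of speed $K^i U$ on each of which
\[(\vv,S) + \sum_{j<i} (\w_j,W_j)\]
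is constant and of size at most $K^i U$. We apply Lemma \ref{l:Step} with $\lambda = 2^i$ in each cell of $\mathcal{E}_i$. We denote by $(\w_i,W_i)$ the sum of the perturbations and by $\mathcal{E}_{i+1}$ the family of all the new cells.

By Lemma \ref{l:Step}(iii), $m_\alpha(\mathcal{E}_{i+1},t) \leq C_\alpha 2^{-i(1-\alpha)} m_\alpha(\mathcal{E}_i,t)$, and so
\begin{equation} \label{e:Decay}
m_\alpha(\mathcal{E}_i,t) \leq C_\alpha^i \, 2^{-(1-\alpha) i(i-1)/2} \, m_\alpha(\mathcal{E}_0,t).
\end{equation}
Lemmas \ref{l:Sobolev} and \ref{l:Step}(i)--(ii) give
\[\norm{\w_i(t)}_{\dot{W}^{\sigma,q}}^q \leq C 2^i (K^i U)^q \, m_{\sigma q}(\mathcal{E}_i,t), \qquad \norm{W_i(t)}_{L^1} \leq C (K^i U)^2 \, m_0(\mathcal{E}_i,t).\]
The factor in \eqref{e:Decay} decays faster than any exponential. Consequently, $(\w,W) \defeq \sum_{i=0}^\infty (\w_i,W_i)$ obeys the claimed estimates by Lemma \ref{l:Whitney} and the triangle inequality.

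All the sums converge absolutely in $L^1(\R^{d+1})$, so that $(\w,W)$ is a relaxed solution. Finally, the sets $\bigcup \mathcal{E}_i$ decrease, and their measures tend to zero by \eqref{e:Decay}. Almost every point of $\Omega$ thus lies in $\bigcup \mathcal{E}_i \setminus \bigcup \mathcal{E}_{i+1}$ for some $i$. Almost everywhere in this set the state is exact after step $i$, and the later steps leave it unchanged.
\end{proof}

\section{The proof of Theorem \ref{t:Main}} \label{s:Main}
We may assume that $\uu_0 \neq 0$. By the Calder\'on-Zygmund inequality there is $\psi \in W^{2,p}_{\mathrm{loc}}(\R^d;\R^d)$ such that
\[\Delta \psi = \uu_0, \qquad \nabla \Div \psi = 0, \qquad \norm{g}_{L^p} \leq C \norm{\uu_0}_{L^p}, \quad \text{where } g \defeq \abs{\nabla^2 \psi}.\]
We denote by $\mathcal{M}$ the uncentred maximal operator over axis-parallel cubes.

\subsection{Local turnover times}
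For a dyadic cube $Q$ with parent $\hat{Q}$ we define
\[U_Q \defeq \sup_{P \supset Q} \avg{g}_P, \qquad \tau_Q \defeq \frac{\ell(Q)}{U_Q}, \qquad R_Q \defeq Q \times [\tau_Q,\tau_{\hat{Q}}),\]
where the supremum runs over all axis-parallel cubes $P \supset Q$. We have
\begin{equation} \label{e:Bounds on U}
0 < U_Q \leq \ell(Q)^{-d/p} \norm{g}_{L^p}, \qquad U_Q \leq \mathcal{M} g \quad \text{on } Q.
\end{equation}
If $P \supset Q$, then $3P \supset \hat{Q}$. Hence $U_{\hat{Q}} \leq U_Q \leq 3^d U_{\hat{Q}}$, that is,
\begin{equation} \label{e:Doubling}
2 \tau_Q \leq \tau_{\hat{Q}} \leq 2 \cdot 3^d \tau_Q.
\end{equation}
In the same way, two cubes of equal size whose distance is at most a fixed multiple of their side length have comparable values of $U$ and $\tau$. By \eqref{e:Doubling}, the boxes $R_Q$ form a locally finite partition of $\R^d \times (0,\infty)$.

\begin{lemma} \label{l:Relaxed}
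There exists a relaxed solution $(\vv,S)$ on $\R^d \times (0,\infty)$ such that $\vv(t) \to \uu_0$ in $\mathcal{D}'(\R^d)$ as $t \to 0$. In each box $R_Q$ it has size at most $C U_Q$ and is locally constant outside at most $C$ hyperplanes.
\end{lemma}

\begin{proof}
For $t > 0$ let
\[\Theta(x,t) \defeq \sum_{k \leq 0} B_{d+1}(x,t-k).\]
Only finitely many terms are non-zero in $\{t > 0\}$, so that $\Theta$ is $C^1$ and piecewise quadratic with finitely many knot planes. By \eqref{e:Spline}, $\Theta(x,t) = B_d(x)$ for $t \leq 1$ and $\Theta(x,t) = 0$ for $t \geq d+3$, and $0 \leq \Theta(x,t) \leq B_d(x)$ for all $t$.

For $Q = 2^{-j}(k+[0,1)^d)$ we set $\Theta_Q(x,t) \defeq \Theta(2^j x - k, t/\tau_Q)$. We apply Lemma \ref{l:Quasi-interpolation} to the components of $\psi$ and define
\[\Psi_j \defeq P_j \psi + \sum_{\ell(Q') < 2^{-j}} \gamma_{Q'} \Theta_{Q'}, \quad \text{so that} \quad \Psi_{j-1} - \Psi_j = \sum_{\ell(Q') = 2^{-j}} \gamma_{Q'} (\Theta_{Q'} - B_{Q'}).\]

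Fix a dyadic cube $Q$ with $\ell(Q) = 2^{-i}$, and suppose that the support of $B_{Q'}$ meets $Q$. Then $Q'$ lies within distance $C\ell(Q')$ of a dyadic cube $Q''$ of its own size that contains $Q$ or is contained in $Q$. Thus $\tau_{Q'}$ is comparable to $\tau_{Q''}$. By \eqref{e:Doubling} there is $N = N(d) \in \N$ such that, in $R_Q$,
\[\Theta_{Q'} = B_{Q'} \quad \text{if } \ell(Q') \geq 2^N \ell(Q), \qquad \Theta_{Q'} = 0 \quad \text{if } \ell(Q') \leq 2^{-N} \ell(Q).\]
It follows that the sums defining $\Psi_j$ are locally finite in $\{t > 0\}$ and that $\Psi_j$ becomes locally independent of $j$ as $j \to -\infty$. The limit $\Psi$ belongs to $C^{1,1}_{\mathrm{loc}}$, and
\begin{equation} \label{e:Local form}
\Psi = P_{i-N} \psi + \sum_{2^{-N} < \ell(Q')/\ell(Q) < 2^N} \gamma_{Q'} \Theta_{Q'} \qquad \text{in } R_Q.
\end{equation}

At most $C$ splines contribute to \eqref{e:Local form}, and for all their cubes the quantities $\ell$, $U$ and $\tau$ are comparable to those of $Q$. Since $\avg{g}_{LQ'} \leq U_{Q'}$, estimate \eqref{e:Quasi-interpolation} gives
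\begin{equation} \label{e:Bounds on Psi}
\abs{\nabla^2 \Psi} \leq C U_Q, \qquad \abs{\partial_t \nabla \Psi} \leq C \frac{\ell(Q) U_Q}{\tau_Q} = C U_Q^2 \qquad \text{a.e. in } R_Q.
\end{equation}
It also gives $\avg{\abs{\Psi(t)-\psi}}_Q \leq C \ell(Q)^2 U_Q$ for $t \in [\tau_Q,\tau_{\hat{Q}})$. For such $t$ we have $\ell(Q)^{1+d/p} \leq t \norm{g}_{L^p}$ by \eqref{e:Bounds on U}. As $U_Q \leq \mathcal{M} g \in L^1_{\mathrm{loc}}$ on $Q$, we conclude that $\Psi(t) \to \psi$ in $L^1_{\mathrm{loc}}$ when $t \to 0$.

We now set
\[\vv \defeq \Delta \Psi - \nabla \Div \Psi, \qquad S \defeq \partial_t \big( 2 (\Div \Psi) I - \nabla \Psi - (\nabla \Psi)^T \big).\]
Then $\Div \vv = 0$, $\Div S = -\partial_t \vv$ and $\vv(t) \to \Delta \psi - \nabla \Div \psi = \uu_0$ in $\mathcal{D}'$. The remaining claims follow from \eqref{e:Local form} and \eqref{e:Bounds on Psi}.
\end{proof}

\subsection{The weak solution}
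Let $\Omega_Q$ be the interior of $R_Q$ with the hyperplanes of Lemma \ref{l:Relaxed} removed. Proposition \ref{p:Realisation}, applied in $\Omega_Q$ with $U = CU_Q$, gives a relaxed solution $(\w_Q,W_Q)$. We define
\[\uu \defeq \vv + \sum_Q \w_Q, \qquad \tilde{S} \defeq S + \sum_Q W_Q.\]
For a.e. $t \in [\tau_Q,\tau_{\hat{Q}})$, the case $\sigma = 0$ of Proposition \ref{p:Realisation} and \eqref{e:Bounds on U} yield
\[\int_Q (\abs{\vv}^p + \abs{\w_Q}^p) \, dx \leq C \int_Q (\mathcal{M} g)^p dx, \qquad \int_Q (\abs{S} + \abs{W_Q}) \, dx \leq C \int_Q (\mathcal{M} g)^2 dx.\]
At each time these cubes $Q$ partition $\R^d$, and so $\norm{\uu}_{L^\infty(0,\infty;L^p)} \leq C \norm{\uu_0}_{L^p}$.

Since $p \geq 2$, the same bounds show that $\sum_Q (\w_Q,W_Q)$ converges in $L^1_{\mathrm{loc}}(\R^{d+1})$. This sum is therefore a relaxed solution on all of $\R^{d+1}$ that vanishes for $t < 0$. Likewise, $(\vv,S)$ is locally integrable up to $t = 0$, where $\vv$ has the trace $\uu_0$. Hence
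\[\int_0^\infty \int_{\R^d} (\uu \cdot \partial_t \varphi + \tilde{S} : \nabla \varphi) \, dx \, dt + \int_{\R^d} \uu_0 \cdot \varphi(\cdot,0) \, dx = 0\]
for all $\varphi \in C_c^\infty(\R^d \times [0,\infty))$. As $(\uu,\tilde{S})$ is exact almost everywhere, $\uu$ is a weak solution of \eqref{e:Euler}.

\subsection{The space-time estimates}
Suppose \eqref{e:Exponents} holds. Then
\[\sigma = \frac{d}{q} - \frac{1}{r} \left( \frac{d(r-1)}{p} - 1 \right) \leq \frac{d}{q} - \frac{d-1}{r} \leq \frac{1}{q}.\]
Equality throughout would require $r = p+1 = q$, which is excluded. Thus $\sigma r \leq \sigma q < 1$.

In the variables $(x/\ell(Q),t/\tau_Q)$, the set $\Omega_Q$ is a box of roughly unit size from which at most $C$ hyperplanes have been removed. Hence
\[\iint_{\Omega_Q} \delta_{\Omega_Q,CU_Q}^{-\sigma q} \, dx \, dt \leq C \ell(Q)^{d-\sigma q} \tau_Q.\]
We use Proposition \ref{p:Realisation} for $\w_Q$ and Lemma \ref{l:Sobolev}(ii) for $1_{R_Q} \vv$ to get
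\begin{equation} \label{e:One box}
\int_0^\infty \norm{(1_{R_Q} \uu)(t)}_{\dot{W}^{\sigma,q}}^q dt \leq C U_Q^q \, \ell(Q)^{-\sigma q} \abs{Q} \tau_Q.
\end{equation}

We sort the cubes by amplitude and size. For $k,j \in \Z$ let $\mathcal{Q}_{k,j}$ consist of the dyadic cubes with $2^k \leq U_Q < 2^{k+1}$ and $\ell(Q) = 2^j$, and put
\[\uu_{k,j} \defeq \sum_{Q \in \mathcal{Q}_{k,j}} 1_{R_Q} \uu, \qquad \mu_k \defeq \abs{\{\mathcal{M} g \geq 2^k\}}.\]
The cubes in $\mathcal{Q}_{k,j}$ are disjoint, and by \eqref{e:Bounds on U} their total measure is at most $\mu_k$. In particular, $\mathcal{Q}_{k,j}$ is empty unless $2^{jd} \leq \mu_k$. By \eqref{e:Doubling}, $\uu_{k,j}$ vanishes for $t > C 2^{j-k}$. H\"older's inequality, Lemma \ref{l:Sobolev}(i) and \eqref{e:One box} now give
\begin{align*}
\int_0^\infty \norm{\uu_{k,j}(t)}_{\dot{W}^{\sigma,q}}^r dt
&\leq C (2^{j-k})^{1-r/q} \big( 2^{kq} \, 2^{-j\sigma q} \mu_k \, 2^{j-k} \big)^{r/q} \\
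&= C \, 2^{j(1-\sigma r)} \, 2^{k(r-1)} \mu_k^{r/q}.
\end{align*}

Since $r \leq q$, Lemma \ref{l:Sobolev}(i) also implies $\norm{\uu(t)}_{\dot{W}^{\sigma,q}}^r \leq C \sum_{k,j} \norm{\uu_{k,j}(t)}_{\dot{W}^{\sigma,q}}^r$. We sum the geometric series over $2^j \leq \mu_k^{1/d}$ and note that $\frac{r}{q} + \frac{1-\sigma r}{d} = \frac{r-1}{p}$ by the definition of $\sigma$. This gives
\[\int_0^\infty \norm{\uu(t)}_{\dot{W}^{\sigma,q}}^r dt \leq C \sum_{k \in \Z} \big( 2^{kp} \mu_k \big)^{\frac{r-1}{p}} \leq C \Big( \sum_{k \in \Z} 2^{kp} \mu_k \Big)^{\frac{r-1}{p}} \leq C \norm{\mathcal{M} g}_{L^p}^{r-1},\]
where the second inequality uses $r - 1 \geq p$. The maximal theorem yields \eqref{e:Main estimate}, and Theorem \ref{t:Main} is proved. \qed

\section{The proofs of Theorems \ref{t:Lebesgue} and \ref{t:LEI} and the corollary} \label{s:Necessity}

\subsection{The proof of Theorem \ref{t:Lebesgue}}

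\begin{proof}[Proof of \eqref{i:Exponents} $\Rightarrow$ \eqref{i:All data} $\Rightarrow$ \eqref{i:Non-meagre}]
The exponents $r = p+1$, $q = \frac{(p+1)d}{d-1}$ and $\sigma = 0$ satisfy \eqref{e:Exponents}. We interpolate the resulting estimate with the bound in $L^\infty(0,\infty;L^p)$ and obtain \eqref{i:All data}. The second implication is Baire's theorem.
\end{proof}

For the necessity we fix a solenoidal $\varphi \in C_c^\infty(\R^d)$ with $\norm{\varphi}_{L^2} = 1$; the constants below may depend on $\varphi$. Let $\mathbf{a} \in C_c^\infty$ be solenoidal, $\epsilon > 0$, $n \in \N$ and $b \defeq \epsilon n^{-1/p}$. Given $\ell_1,\dots,\ell_n > 0$ we choose points $x_k$ so that $\mathbf{a}$ and the fields $\varphi_k \defeq \varphi((\cdot-x_k)/\ell_k)$ have pairwise disjoint supports. The open set
\[\mathcal{O} \defeq \Big\{ \uu_0 \in L^p_\sigma : \ell_k^{d/p-d} \int \uu_0 \cdot \varphi_k \, dx > \frac{b}{2} \text{ for } k = 1,\dots,n \Big\}\]
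contains $\mathbf{a} + b \sum_k \ell_k^{-d/p} \varphi_k$, whose distance from $\mathbf{a}$ is $\epsilon \norm{\varphi}_{L^p}$. Hence a set $Y \subset L^p_\sigma$ is nowhere dense if, for all $\mathbf{a}$ and $\epsilon$, we can choose $n$ and $\ell_k$ so that $\mathcal{O} \cap Y = \emptyset$.

Let $\uu$ be a weak solution with datum in $\mathcal{O}$, and write
\[F(t) \defeq \norm{\uu(t)}_{L^s}, \qquad b_k(t) \defeq \ell_k^{d/p-d} \int \uu(t) \cdot \varphi_k \, dx.\]
By \eqref{e:Weak}, $b_k$ has an absolutely continuous representative with $b_k(0) > b/2$, and for a.e. $t$,
\begin{equation} \label{e:Coefficients}
\abs{b_k} \leq C \ell_k^{d/p-d/s} F, \qquad \abs{b_k'} \leq C \ell_k^{d/p-1-2d/s} F^2.
\end{equation}
Set $\gamma \defeq \frac{d}{p} - \frac{d}{s} - \frac{1+d/p}{r}$. If $r < \infty$, it follows that
\begin{equation} \label{e:Power of coefficient}
\Big\lvert \frac{d}{dt} \abs{b_k}^{r-1} \Big\rvert \leq C \ell_k^{r\gamma} F^r.
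\end{equation}

\begin{proof}[Proof that \eqref{i:Non-meagre} implies \eqref{e:Scaling}]
This is the result of~\cite{GKL23,Lin24} quoted in the introduction; we include the argument since it is immediate here. Suppose $\gamma \neq 0$, and let $Y_N$ be the set of data that have a weak solution with $\norm{F}_{L^r(0,\infty)} \leq N$. Take $n = 1$ and suppose $\uu_0 \in \mathcal{O} \cap Y_N$.

If $r < \infty$, then $b_1 \in L^r(0,\infty)$, and \eqref{e:Power of coefficient} gives $(b/2)^{r-1} \leq C \ell_1^{r\gamma} N^r$. If $r = \infty$, \eqref{e:Coefficients} gives $b/2 \leq C \ell_1^\gamma N$. Both inequalities fail when $\ell_1^\gamma$ is small. Thus $\bigcup_N Y_N$ is meagre.
\end{proof}

\begin{proof}[Proof of the last claim and of \eqref{i:Non-meagre} $\Rightarrow$ \eqref{i:Exponents}]
Suppose $\gamma = 0$ and $2 < r < p+1$. Let now $Y_N$ be the set of data that have a weak solution on $[0,1/N)$ with $\norm{F}_{L^r(0,1/N)} \leq N$. Suppose $\uu_0 \in \mathcal{O} \cap Y_N$. With $\theta_k \defeq \ell_k^{1+d/p}$, the bounds \eqref{e:Coefficients} read
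\[\abs{b_k} \leq C \theta_k^{1/r} F, \qquad \abs{b_k'} \leq C \theta_k^{2/r-1} F^2.\]
If $\kappa \in (0,1/2)$ and $J_k \defeq [\kappa \theta_k, \theta_k/\kappa] \subset (0,1/N)$, H\"older's inequality gives
\[\abs{b_k(\kappa \theta_k) - b_k(0)} \leq C \kappa^{1-2/r} N^2, \qquad \min_{J_k} \abs{b_k} \leq C \kappa^{1/r} N.\]
Given $n$, we choose $\kappa$ so small that both right-hand sides are at most $b/8$. We then choose the scales $\ell_k$ so that the intervals $J_k$ are disjoint and lie in $(0,1/N)$. These choices do not depend on $\uu_0$.

Within $J_k$, the function $\abs{b_k}$ drops from at least $3b/8$ to at most $b/8$. Hence \eqref{e:Power of coefficient} implies $\int_{J_k} F^r dt \geq b^{r-1}/C$. Summing over $k$, we get
\[C N^r \geq n b^{r-1} = \epsilon^{r-1} n^{1-\frac{r-1}{p}}.\]
Since $r - 1 < p$, this is false for large $n$. Thus every $Y_N$ is nowhere dense.
\end{proof}

\subsection{The proof of Theorem \ref{t:LEI}}
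We localise the usual weak-strong uniqueness argument around a steady flow. Let $Y_N$ be the set of data that have a weak solution $\uu \in L^\infty(0,1/N;L^2)$ satisfying \eqref{e:LEI} and $\norm{\uu}_{L^3(0,1/N;L^3)} \leq N$. Suppose that $\overline{Y_N}$ contains a closed ball of radius $\epsilon$ centred at a solenoidal field $\mathbf{a} \in C_c^\infty$.

By Gavrilov's theorem~\cite{Gav19}, there is a non-zero steady solution $\mathbf{g} \in C_c^\infty(\R^3)$ of the Euler equations. After rescaling we may assume that
\[\norm{\mathbf{g}}_{L^2} = \epsilon, \qquad \norm{\mathbf{g}}_{L^3}^3 > N^4.\]
The set $Y_N$ is translation invariant, and so $\mathbf{g} + \mathbf{a}(\cdot - 4k e_1) \in \overline{Y_N}$ for all $k \in \N$. We pick data $\uu_0^k \in Y_N$ within distance $1/k$ of these points, together with corresponding solutions $\uu^k$.

Let $\phi_k \defeq \phi(\cdot/k)$, where $\phi \in C_c^\infty(B(0,2);[0,1])$ equals $1$ in $B(0,1)$. For large $k$ we have $\phi_k = 1$ on the support of $\mathbf{g}$ and $\phi_k = 0$ on that of $\mathbf{a}(\cdot-4ke_1)$. By the Calder\'on-Zygmund inequality, the flux term in \eqref{e:LEI} is at most $CN^3/k$. Thus, uniformly for a.e. $t \in (0,1/N)$,
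\[\int \abs{\uu^k(t)}^2 \phi_k \, dx \leq \norm{\mathbf{g}}_{L^2}^2 + o(1).\]
We next test the equation with $\mathbf{g}$. Since $(\mathbf{g} \cdot \nabla) \mathbf{g}$ is a gradient and $\uu^k$ is solenoidal,
\[\int \uu^k(t) \cdot \mathbf{g} \, dx = \norm{\mathbf{g}}_{L^2}^2 + o(1) + \int_0^t \int (\uu^k-\mathbf{g}) \otimes (\uu^k-\mathbf{g}) : \nabla \mathbf{g} \, dx \, d\tau.\]
Therefore $y_k(t) \defeq \int \abs{\uu^k(t)-\mathbf{g}}^2 \phi_k \, dx$ satisfies
\[y_k(t) \leq o(1) + 2 \norm{\nabla \mathbf{g}}_{L^\infty} \int_0^t y_k(\tau) \, d\tau.\]
By Gr\"onwall's inequality, $\uu^k \to \mathbf{g}$ in $L^2_{\mathrm{loc}}(\R^3 \times (0,1/N))$. Fatou's lemma then gives $\norm{\mathbf{g}}_{L^3}^3/N \leq N^3$, a contradiction. Hence $\bigcup_N Y_N$ is meagre. \qed

\subsection{The proof of Corollary \ref{c:Besov}}
If $3 < r < 11/3$, we use Theorem \ref{t:Main} with $q = r$, in which case $\sigma = \beta_r$, and the embedding $\dot{B}^{\beta_r}_{r,r} \hookrightarrow \dot{B}^{\beta_r}_{r,m}$.

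Suppose $r < 3$. Choose $\tilde{r} \in (\max\{r,2\},3)$ and define $s > 9/2$ by $\frac{5}{2\tilde{r}} + \frac{3}{s} = \frac{3}{2}$. Bernstein's inequality gives
\[L^2 \hookrightarrow \dot{B}_{s,\infty}^{-\frac{5}{2\tilde{r}}}, \qquad \dot{B}_{r,m}^{\beta_r} \hookrightarrow \dot{B}_{s,\infty}^{\frac{5}{2r}-\frac{5}{2\tilde{r}}}.\]
By interpolation~\cite[Proposition 2.22]{BCD11},
\[\norm{\uu(t)}_{L^s} \leq C \norm{\uu(t)}_{\dot{B}^0_{s,1}} \leq C \norm{\uu(t)}_{L^2}^{1-r/\tilde{r}} \norm{\uu(t)}_{\dot{B}^{\beta_r}_{r,m}}^{r/\tilde{r}}.\]
Every solution in the class under consideration thus belongs to $L^{\tilde{r}}(0,\infty;L^s)$, and the set of data is meagre by Theorem \ref{t:Lebesgue}.

Finally, let $r = 3$ and $m < \infty$. Since $L^2 \cap \dot{B}^{1/3}_{3,m} \hookrightarrow L^3$, we have $\uu \in L^3(0,T;L^3)$ for all $T < \infty$. We recall the argument of~\cite{CET94,DR00} which gives equality in \eqref{e:LEI}. Denote spatial mollification at scale $\rho$ by a subscript, multiply the mollified equation by $2\phi \uu_\rho$ and integrate from time $0$, where $\uu_\rho = (\uu_0)_\rho$. This yields equality in \eqref{e:LEI} for the mollified fields, up to the term
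\[2 \int_0^t \int \big( (\uu \otimes \uu)_\rho - \uu_\rho \otimes \uu_\rho \big) : \nabla (\phi \uu_\rho) \, dx \, d\tau.\]
As $\rho \to 0$, the part containing $\nabla \phi$ vanishes because $\uu \in L^3(0,T;L^3)$. The other part is bounded by
\[C \int_0^t \rho^{-1} \sup_{\abs{y} \leq \rho} \norm{\uu(\cdot+y,\tau)-\uu(\cdot,\tau)}_{L^3}^3 d\tau.\]
This tends to zero by dominated convergence, since $m < \infty$. Thus \eqref{e:LEI} holds, and the set of data is meagre by Theorem \ref{t:LEI}. \qed

\end{document}
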